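\documentclass[11pt]{article}
\usepackage{fullpage,microtype}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\hub}{hub}
\DeclareMathOperator{\miss}{miss}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\bud}{bud}

\title{A Polynomial-Time Approximation Scheme for Directed Feedback Vertex Set
in Graphs of Bounded Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A directed feedback vertex set of a digraph is a set of vertices that meets every
directed cycle. Finding one of minimum cost is NP-hard even in planar digraphs. The
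best published approximation ratios are $2.4$ for planar digraphs and $O(g)$ for
digraphs of genus $g$. We give a deterministic polynomial-time approximation scheme
for the problem, with arbitrary nonnegative vertex costs, on every fixed surface,
orientable or not.
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a digraph with a cost $c(v)\ge0$ on each vertex. A \emph{directed
feedback vertex set} (DFVS) is a set $Z\subseteq V$ such that $G-Z$ is acyclic. We
write $\OPT$ for the least cost of such a set. Computing $\OPT$ is one of the
problems on Karp's list \cite{Karp}.

General digraphs admit an $O(\log n\log\log n)$-approximation \cite{Seymour,ENSS}.
The unique games conjecture excludes every constant ratio \cite{GL}, and a recent
preprint derives the same conclusion from $\mathrm{P}\ne\mathrm{NP}$ \cite{OpenAI}.
For planar digraphs, Goemans and Williamson \cite{GW} gave a constant ratio, which
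Berman and Yaroslavtsev \cite{BY} brought to $2.4$. The arc-deletion version is
solvable exactly in the plane, by the Lucchesi--Younger theorem \cite{LY}. Recent
work on the planar vertex version gives a polynomial kernel \cite{SX} and
single-exponential parameterized algorithms \cite{LSX}. The result closest to ours
is that of Sun \cite{Sun}, who obtained an $O(g)$-approximation in orientable genus
$g$ by rounding the cycle-covering linear program.

The undirected weighted problem has an approximation scheme on every fixed surface
\cite{CCKMM}. We show that the directed problem has one as well.

\begin{theorem}\label{main}
For every fixed $g\ge0$ and $\eps>0$ there is a deterministic polynomial-time
algorithm that, given a vertex-weighted digraph of Euler genus at most $g$, returns a
DFVS of cost at most $(1+\eps)\OPT$.
\end{theorem}

The ratio is best possible unless $\mathrm{P}=\mathrm{NP}$. Indeed, replacing edges
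by $2$-cycles encodes planar vertex cover, which is strongly NP-hard \cite{GJS}; this
also excludes a fully polynomial scheme. Theorem~\ref{main} covers minimum-cost
feedback arc set too: subdivide each arc and make the original vertices expensive.

The exponent in our running time depends on $g$ and $\eps$, and we make no attempt to
optimize it. We do not know whether this dependence can be removed, or whether the
theorem extends to all proper minor-closed classes. Our guarantee is relative to
$\OPT$ and gives no new bound on the integrality gap.

We will prove the following additive statement.

\begin{theorem}\label{additive}
For fixed $g$ and $\eps>0$, given a digraph of Euler genus at most $g$ and a DFVS
$X$, we can find in polynomial time a DFVS of cost at most $\OPT+\eps\,c(X)$.
\end{theorem}

To deduce Theorem~\ref{main}, assume that costs are integers, $\OPT\ge1$ and
$\eps\le1$. Apply Theorem~\ref{additive} repeatedly with parameter $\eps/4$, starting
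from $X=V$. After $k$ rounds the cost is at most $(1+\eps/3)\OPT+4^{-k}c(V)$, so
$O(\log(c(V)/\eps))$ rounds suffice.

\subsection{Our techniques}

In the plane, deleting vertices to make $G$ acyclic amounts to buying connections
that make the dual digraph strongly connected \cite{LY,SX}. On a surface the dual
must also contain cycles in all homology directions. Our algorithm searches for a
dual subgraph with these properties.

We first remove cheap directed cuts until the known solution $X$ can be routed to and
from a root with bounded congestion. This is a one-root version of well-linked
decomposition \cite{CKS}. The flows give a tree on which almost every vertex of $X$,
by cost, has a root path that meets an optimal solution only a bounded number of
times.

The dual cycles needed for homology may still cross this tree very often. When that
happens we find cheap dual cycles that cut off planar parts of the surface, and we
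solve those parts separately. Cheap separators are also used in \cite{Sun}, there to
lower the genus.

In the remaining case a minimal dual solution has bounded width once the surface is
cut along the tree. Small width of minimal strongly connected subgraphs has been
exploited in \cite{CFHM}. Our dynamic program indexes subproblems by intervals around
the tree, as in \cite{EMV,MPP}. The solution can cross a tree path any number of
times, so we cannot record all crossings. We prove that boundedly many facts about a
piece are enough to exchange it for any other piece with the same facts. This is
in the spirit of protrusion replacement \cite{BFLPST}, although our pieces have
boundaries of unbounded size.

\section{Preliminaries}

Costs are integers. Vertices of cost zero and vertices with a loop are put into the
solution at the outset. We fix $g$ and $0<\eps\le1$, and call a quantity
\emph{bounded} if it is at most a function of $g$ and $\eps$.

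Throughout, $\Sigma$ is a closed connected surface of Euler genus at most $g$. A
graph in $\Sigma$ is \emph{cellular} if all its faces are open discs. For a connected
graph of Euler genus at most $g$, a cellular embedding in such a surface can be found
in polynomial time \cite{Mohar}. An open subset of $\Sigma$ is \emph{planar} if each
of its components embeds in the sphere.

Let $\wt\Sigma$ be $\Sigma$ if $\Sigma$ is orientable, and its orientable double cover
otherwise. We fix an orientation of $\wt\Sigma$, write a tilde for preimages, and let
$d\le2g$ be the rank of $H_1(\wt\Sigma)$. For orientable surfaces all tildes can be
ignored. We use Steinitz's theorem \cite{Steinitz}: if a set of vectors positively
spans a $k$-dimensional vector space, then at most $2k$ of them already do.

Let $G$ be cellular in $\Sigma$. We draw a graph $D$ with three kinds of nodes: a
\emph{face node} in each face of $G$, a \emph{gate} at the midpoint of each arc, and a
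\emph{hub} at each vertex. Each gate is joined to the face node on either side of it.
For each corner of a face, the hub and the face node are joined by two parallel
edges, which bound a digon. We identify hubs with vertices, and write $D_Z$ for $D$
without the hubs outside $Z$.

Every edge of $D$ has a \emph{crossing direction}. At a gate it is the direction of
the arc of $G$; at a hub it points into the digon. We direct the edges of $\wt D$ so
that a curve crossing an arc in this direction sees the arc pass from left to right.
Thus every gate of $\wt D$ has one entering and one leaving arc, and the two arcs of a
digon are opposite.

The \emph{face digraph} of a subgraph $K\subseteq D$ has the faces of $K$ as vertices
and one arc across each edge of $K$, in its crossing direction. We call $K$
\emph{balanced} if its face digraph is acyclic. A balanced graph has no node of degree
one.

\begin{lemma}\label{dual}
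\begin{enumerate}[(a)]
\item $K$ is balanced if and only if the arcs of $\wt K$ are the support of a
nonnegative null-homologous circulation. In that case the components of $\wt K$ are
strongly connected, and its directed cycles positively span the image of
$H_1(\wt K;\R)$ in $H_1(\wt\Sigma;\R)$. If $K$ is also cellular, then $\wt K$ is
strongly connected and this image is the whole space.
\item If $Z$ is a DFVS, then $D_Z$ is balanced and cellular.
\item Suppose that the closed walks of $\wt D_Z$ positively span
$H_1(\wt\Sigma;\R)$. If some lift of a gate lies on a closed walk of $\wt D_Z$, then
no directed cycle of $G-Z$ passes through that gate.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Number the faces of a balanced $K$ in topological order. The jumps of this
numbering across the arcs of $\wt K$ form the circulation. Conversely, a cycle of the
face digraph gives a closed curve in $\wt\Sigma$ that has positive intersection number
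with every nonnegative circulation supported on all of $\wt K$. Adding a large
multiple of the null-homologous circulation makes any cycle of $\wt K$ nonnegative
without changing its class. The other claims follow, since a cellular graph is
connected and carries all homology.

(b) The faces of $D_Z$ are one disc around each vertex outside $Z$, the digons, and
one quadrilateral around each half-arc at a vertex of $Z$. Digons are sinks of the
face digraph. Each quadrilateral is a source or leads only to digons. The rest of the
face digraph has the same adjacencies as $G-Z$.

(c) Such a cycle, traversed twice if necessary, lifts to a closed walk through the
given lift of the gate. This walk has nonnegative intersection number with every
closed walk of $\wt D_Z$, and positive intersection number with one of them. This
contradicts positive spanning.
\end{proof}

\section{Routing a solution to a root}

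Put $\kappa=1+1/\eps$.

\begin{definition}\label{rooted}
A \emph{rooted instance} consists of a connected digraph $G$, a vertex $r$ of cost
zero that has an out-arc, a set $X\not\ni r$ such that $X\cup\{r\}$ is a DFVS, and two
flows on paths. The flow $f^+$ sends $c(v)$ units from $r$ to each $v\in X$, and $f^-$
sends $c(v)$ units from each $v\in X$ to $r$. Each of them uses each vertex $u\ne r$
for at most $\kappa c(u)$ units.
\end{definition}

The sum $f=f^++f^-$ is a circulation. For a vertex set $Z$, let $f(Z)$ be the sum of
the flows through its vertices. For $K\subseteq D$, let $f(K)$ be the sum of the flows
through its gates.

\begin{lemma}\label{pieces}
Given $G$ and a DFVS $X$, we can find in polynomial time a set $S_0$ with
$c(S_0)\le\eps c(X)$ and disjoint vertex sets $A_i$ such that every directed cycle of
$G-S_0$ lies in one $G[A_i]$. For each $i$ we also get a rooted instance
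$(G_i,r,X\cap A_i)$ with $G_i-r=G[A_i]$, whose Euler genus is at most that of $G$.
\end{lemma}

\begin{proof}
Take a connected component $G_0$ of $G$ and attach a new vertex $r$ to one of its
vertices. We maintain a nonempty set $A\subseteq V(G_0)$ whose complement, including
$r$, is connected. We also maintain a set $S_A\subseteq V(G_0)\setminus A$ with
$c(S_A)\le\eps c(X\cap A)$, such that in $G_0-S_A$ either no arc enters $A$ or no arc
leaves $A$. Initially $A=V(G_0)$ and $S_A=\emptyset$.

Form $G_A$ by contracting the complement of $A$ into $r$ and making all connections at
$r$ two-way. This does not increase the genus. If $G_A$ has both flows for $X\cap A$,
output it, add $S_A$ to $S_0$, delete $A\cup S_A$ from $G$, and start again.

Otherwise suppose, by symmetry, that $f^+$ does not exist. The max-flow min-cut
theorem gives $S\subseteq A$ with $\kappa c(S)<c((X\cap A)\setminus B)$, where $B$ is
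the set of vertices of $A$ reachable from $r$ in $G_A-S$. We may assume that $S$
consists of out-neighbours of $B\cup\{r\}$. Let $A'=A\setminus(B\cup S)$. Then
$c(S)<\eps c(X\cap A')$, the complement of $A'$ is connected, and no arc enters $A'$
in $G_0-S$. Also $A'\ne A$, because $r$ has an out-neighbour. Replace $(A,S_A)$ by
$(A',S)$ and continue.

The sets that are output are disjoint, which gives the cost bound. A cycle of $G-S_0$
lies in the first such set that it meets.
\end{proof}

\section{Separating off planar parts}

The next proposition is proved in Section~\ref{sec:dp}. In this section we deduce
Theorem~\ref{additive} from it.

\begin{prop}\label{dp}
Let $\lambda$ be bounded. Suppose we are given a digraph $G$ cellular in $\Sigma$, a
set $V_0$ of deletable vertices, a vertex $r\in V_0$ of cost zero that has an out-arc,
a set $X\subseteq V_0\setminus\{r\}$, a number $\Phi\ge c(X)$, and flows $f^\pm$ as in
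Definition~\ref{rooted} but without capacities. Suppose there exist a DFVS $O$ with
$r\in O\subseteq V_0$ and a balanced cellular $K\subseteq D_O$ containing $r$ such that
\[ f(O)+f(K)\le\lambda\Phi . \]
Then we can list in polynomial time subsets of $V_0$, one of which is a set $Z\ni r$
with the following properties: $c(Z)\le c(O)+\eps\Phi$, the closed walks of $\wt D_Z$
positively span $H_1(\wt\Sigma;\R)$, and no directed cycle of $G-Z$ meets $X$.
\end{prop}

Fix a rooted instance, cellular in $\Sigma$, with $\Phi=c(X)>0$. Let $O\ni r$ be an
optimal solution, so that $c(O)\le\Phi$. A face $Y$ of a subgraph of $D$ is the
interior of a compact surface. We call its boundary circles the \emph{circuits} of
$Y$, counting an isolated node as a circuit, and write $b(Y)$ for their number.

\begin{lemma}\label{core}
We can compute a polynomial list of cycles of $D$, each lifting to a directed cycle of
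$\wt D$, with the following property. There are a set $S$ with $c(S)\le\eps\Phi$ and a
balanced $K\subseteq D_{O\cup S}$ containing $r$ such that $(f(O\cup S)+f(K))/\Phi$ is
bounded and every face of $K$ is a disc or is \emph{passive}.

A passive face is planar, and its circuits are cycles from the list, called
\emph{walls}. There are boundedly many walls. They are pairwise disjoint and avoid
$r$, their hubs are in $S$, and each has a passive face on only one side. If $\Sigma$
is the sphere, there are no passive faces.
\end{lemma}

\begin{proof}
Let $O'\supseteq O$ have cost at most $2\Phi$. Then $f(O')\le L:=5\kappa\Phi$. Order
the faces of $D_{O'}$ topologically. A \emph{level} is the set of edges between an
initial segment of this order and the remaining faces. The circulation $f$ leaves the
initial segment at each gate of the level, and it can return only through a vertex of
$O'$. So the total flow through the gates of a level is at most $L$.

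We build $K$ and $S$ in at most $s$ steps, where $s$ depends only on $g$ and is
justified at the end of the proof. Put
\[ N=\lceil16s/\eps\rceil,\qquad R=6NL,\qquad \mu=N^2L/(2\Phi). \]
An arc of $\wt D$ that enters the gate of $e$ gets length $f(e)$. An arc that enters
the hub $v$ gets length $\mu c(v)$. Other arcs get length zero.

The list is built as follows. For each pair of faces of $\wt D$, fix a curve between
them that crosses each edge at most once. For each such curve, each node $u$, each
homology class, and each value of the intersection number with the curve, compute a
shortest closed walk through $u$ with these data and at most $|V(\wt D)|$ arcs. Only
polynomially many classes occur, so dynamic programming does this in polynomial time.
Split the walks into cycles, and list those projections that are cycles.

Start with $S=\emptyset$. By Lemma~\ref{start}, some balanced subgraph of a union of at
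most $2g$ levels of $D_O$ has at most $5g$ components and only planar faces. Let $K$ be
this subgraph together with $r$. On the sphere we take $K=\{r\}$ and are done.

Call a circuit \emph{finished} if it is the far side of a wall added in Case~2 below
and nothing has since been attached to that side. Suppose that a face $Y$ with
$b(Y)\ge2$ has an unfinished circuit $\beta$. Identify $Y$ with one of its lifts, and
shrink each circuit to a node. The part of $D$ in $Y$ becomes a digraph on the sphere.
In it, reset to zero the lengths of the arcs entering hubs of $O\cup S$. Let $\rho(u)$
be the length of a shortest closed walk through $\beta$ and $u$.

\emph{Case 1: another circuit has $\rho\le R$.} Add to $K$ a closed walk of length at
most $R$ through both circuits, and add to $S$ its hubs outside $O\cup S$.

\emph{Case 2: all other circuits have $\rho>R$.} Let $\beta'$ be one of them. Apply
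Lemma~\ref{ring} to the part of $D_{O\cup S}$ in $Y$, with $x=R/3+2jL$ for
$j=0,\dots,N-1$. This gives $N$ disjoint directed cycles that separate $\beta$ from
$\beta'$. Each lies in a level and has $R/3<\rho\le2R/3$ throughout. The hubs on one of
them, $C$, cost at most $2\Phi/N$. So the original length of $C$ is at most
$L+NL\le R/3$.

Take a node $u$ of $C$, and faces $a,a'$ of $D$ in $Y$ incident with $\beta,\beta'$.
When building the list we computed a closed walk $W$ through $u$ that is no longer
than $C$ and is homologous to $C$. It has the same intersection number as $C$ with
one, and hence with every, curve from $a$ to $a'$. A curve running just inside a
circuit of $Y$ misses $C$, so its intersection number with $W$ is zero. Therefore the
arcs of $W$ in $Y$ form a circulation in the shrunken digraph. Its component through
$u$ has length at most $R/3$, so $0<\rho\le R$ on that component. Thus the component
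contains no circuit, and $W$ lies inside $Y$. One of its listed cycles $\omega$
separates $\beta$ from $\beta'$.

Add the wall $\omega$ to $K$ and all its hubs to $S$. Take a closed walk of length at
most $R$ through $\beta$ and a node of $\omega$; it meets no other circuit. Add to $K$
its part from $\beta$ to the first node of $\omega$, and its part from the last node of
$\omega$ back to $\beta$. Add to $S$ their hubs outside $O\cup S$. The side of $\omega$
facing $\beta'$ is now a finished circuit.

In both cases we added a union of closed walks on a sphere. Such a union has an
acyclic face digraph, so $K$ stays balanced. Its faces stay planar. A step increases
$f(K)$ by at most $4R/3$ and $c(S)$ by at most $4R/(3\mu)=16\Phi/N$. Hence
$c(O\cup S)\le2\Phi$ throughout, and the stated bounds hold.

It remains to bound the number of steps. Consider the graph whose vertices are the
components and the faces of $K$ and whose edges are the circuits. It is connected and
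has cycle rank at most $g$. So initially $\sum_Y(b(Y)-1)\le6g$. The values $b-1$ of the
faces that replace $Y$ add up to at most $b(Y)-2$ in Case~1, and to $b(Y)-1$ in Case~2.
Thus $\sum_Y(b(Y)-1)^2$ decreases, unless we are in Case~2 and all circuits other than
$\beta$ lie beyond $\omega$. In that event the sum is unchanged, and the number of
unfinished circuits in faces with $b\ge2$ decreases. This number is always at most
$12g$, so the bound $s$ exists. At the end every face with $b\ge2$ has only finished
circuits and is passive.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{additive}]
We show how to solve a rooted instance at cost at most $c(O)+4\eps\Phi$. Together with
Lemma~\ref{pieces} this gives cost $\OPT+5\eps c(X)$, and we rescale $\eps$.

On the sphere, Lemma~\ref{core} and Proposition~\ref{dp} give the claim directly. So
the theorem holds for planar digraphs. In general we try all choices of walls and
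passive faces, and return the cheapest set found that is a DFVS. Consider the correct
choice. Let $V_p$ be the set of vertices inside passive faces, and let $S_w\subseteq S$
be the set of hubs on walls.

For each passive face $Y$, erase the part of $G$ inside $Y$. Choose a face node on each
wall of $Y$, and join the chosen nodes by a star drawn in $Y$. The rest of $Y$ is an
open disc. Put a new undeletable vertex $y$ in this disc, and extend to $y$ every
half-arc that used to leave a wall into $Y$. Thus an arc with its gate on a wall now
has $y$ as one end, and a half-arc at a hub on a wall becomes an arc between that hub
and $y$.

The resulting digraph $G'$ is cellular in $\Sigma$. Indeed, the faces at the chosen
nodes merge along the star into one disc, and every other face meeting a wall has its
part in $Y$ replaced by a triangle. Contracting the stars turns $K$ into a subgraph
$K'$ of the graph $D'$ built from $G'$. It has the same face digraph as $K$, and all
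its faces are discs.

Let $O'=(O\cup S)\setminus V_p$. A directed cycle of $G'-O'$ cannot cross $K'$, because
$K'$ is balanced. It therefore avoids the new vertices and is a cycle of $G-O$, which
is impossible. So $O'$ is a DFVS of $G'$. Walks of $G$ project to walks of $G'$.
Projecting and shortcutting the flow paths of $X\setminus V_p$ increases neither the
flow through an old vertex nor the flow through a gate of $K'$. So
Proposition~\ref{dp} applies to $G'$ and $X\setminus V_p$. It gives a set $Z$ with
$c(Z)\le c(O')+\eps\Phi$.

By Lemma~\ref{dual}(c), no directed cycle of $G'-(Z\cup S_w)$ crosses a wall. Such a
cycle would therefore be a cycle of $G$ avoiding $X\cup\{r\}$, so there is none. It
follows by projection that every directed cycle of $G-(Z\cup S_w)$ lies in $G[V_p]$.
This digraph is planar. The planar case, started from $X\cap V_p$, solves it at cost at
most $c(O\cap V_p)+\eps\Phi$. The total cost is at most $c(O)+4\eps\Phi$.
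\end{proof}

\section{Solving the remaining case}\label{sec:dp}

We now prove Proposition~\ref{dp}. We may assume that $K$ is minimal among balanced
cellular subgraphs containing $r$. Call its edges \emph{red} and all other edges of $D$
\emph{black}.

\paragraph{The tree.}
An out-tree rooted at $r$ that contains $X$ defines a flow, which sends $c(v)$ units
along the tree to each $v\in X$. The flow $f^+$ dominates a convex combination of
polynomially many such flows. To find it, cancel cycles, and then repeatedly choose an
out-tree in the support and subtract the largest possible multiple of its flow. The
algorithm tries all these trees.

Call the vertices of $O$ and the gates of $K$ \emph{obstacles}. For one of the trees,
the number of obstacles on the root path of $v$, weighted by $c(v)$ and summed over
$X$, is at most $\lambda\Phi$. The same holds for the best paths of $f^-$. Let
$t_0=\lceil2\lambda/\eps\rceil$. Call $v\in X$ \emph{good} if its root path and one of
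its paths in $f^-$ each contain at most $t_0$ obstacles. The other vertices of $X$ cost
at most $\eps\Phi$ in total.

The gates of the arcs leaving $X\cup\{r\}$ are called \emph{terminals}. Extend the tree
by the half-arcs that lead to terminals. Call the result $T$, and regard its edges as
half-arcs. Let $T'\subseteq T$ consist of $r$, the root paths of the good vertices, and
all half-arcs leaving vertices of $X\cup\{r\}$ that lie on these. Every root path of
$T'$ has at most $t_0+1$ obstacles. The algorithm knows $T$ but not $T'$.

Let $H$ be a minimal balanced cellular subgraph of $D_O$ that contains $K$ and all
gates of $T'$. It exists by Lemma~\ref{dual}(b). Two faces are \emph{adjacent} if they
share an edge.

\begin{lemma}\label{shallow}
Let $F_0$ be a face of $H$. No open disc $\Delta$ disjoint from $T'$ contains the
closures of all faces within distance two of $F_0$.
\end{lemma}

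\begin{proof}
Suppose that $\Delta$ exists. Assume first that some face $F$, equal or adjacent to
$F_0$, has a black edge. In a topological order of the faces, let $F'$ be the first
out-neighbour of $F$ across a black edge. If there is none, let $F'$ be the last such
in-neighbour. The faces $F$ and $F'$ lie in one face of $K$. As $K$ is balanced, every
directed path between them in the face digraph of $H$ crosses only black edges. By the
choice of $F'$, no such path visits a third face. So deleting all edges between $F$ and
$F'$ keeps $H$ balanced.

Call a maximal path whose inner nodes have degree two a \emph{thread}; its two ends may
coincide. All edges of a thread separate the same two faces. If the edges between $F$
and $F'$ form one thread, deleting it also keeps $H$ cellular. This contradicts
minimality.

Otherwise take two such edges from different threads. A simple closed curve through $F$
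and $F'$ crosses $H$ only in these two edges, and it bounds a disc
$\Delta'\subseteq\Delta$. The graph $K$ is connected, contains $r\notin\Delta$ and does
not meet the curve, so it misses $\Delta'$. By Lemma~\ref{dual}(a), the two edges are
joined in $\Delta'$ by a path that lifts, together with them, to a directed path.
Delete everything else in $\Delta'$. This enlarges $F$ and $F'$ and removes the other
faces in $\Delta'$, so the graph stays balanced and cellular. Something was deleted,
since the threads were different. This again contradicts minimality.

If $F_0$ and its neighbours have only red edges, then they are faces of $K$. The same
argument, applied to $K$ with $F=F_0$, contradicts the minimality of $K$.
\end{proof}

\paragraph{The decomposition.}
The graph $H\cup T'$ is cellular. Put a new vertex in each of its faces and join it to
every corner of the face by a \emph{plain side}. The plain sides cut $\Sigma$ into
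quadrilaterals, each with an edge of $H\cup T'$ as its diagonal. Split each
quadrilateral whose diagonal is in $T'$ into two triangles. Call the resulting pieces
\emph{tiles}, and call the edges of $T'$ \emph{tree sides}.

The \emph{tile graph} has a vertex in each tile and an edge across each plain side. It
has maximum degree four and is disjoint from $T'$. We claim that its treewidth is
bounded. If not, Theorem~\ref{grid} gives two disjoint discs, each bounded by the
outermost of eight nested cycles of the tile graph. As $T'$ is connected, one of the
discs misses $T'$. Its innermost cycle encloses a vertex of the tiling; let $F_0$ be a
face of $H\cup T'$ at that vertex. Consider the tiles that overlap faces within distance
two of $F_0$. Their corners are at most seven plain sides away from the vertex, and each
plain side crosses at most one of the cycles. So these tiles lie in the interior of the
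disc, contrary to Lemma~\ref{shallow}.

Take a rooted binary tree decomposition of the tile graph, and hang each tile as a leaf
at the highest bag containing it. After making the tree binary again, we have a
hierarchy of sets of tiles, called \emph{clusters}. Its leaves are single tiles, its
root is the set of all tiles, and each cluster has boundedly many plain sides on its
boundary.

Walk around $T$, and order the terminals by their first visits. Assign each terminal to
the triangle at the side of $T'$ that was traversed last, cyclically, up to that visit.
A terminal of $T'$ is then a corner of its triangle. For $v\in X\setminus T'$, all
terminals on arcs leaving $v$ go to the same triangle, and we assign $v$ to it too. Let
$I_A$ be the set of terminals assigned to a cluster $A$.

Call a corner of $T'$ a \emph{switch} for $A$ if exactly one of its two sides has its
triangle in $A$. Each switch contains a plain side on the boundary of $A$, so there are
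boundedly many switches. This has two consequences.
\begin{itemize}
\item $I_A$ is a union of boundedly many intervals.
\item Every tree side on the boundary of $A$ lies on the root path of a switch. Break
these paths at their branch points, at obstacles, and at the ends of plain sides on the
boundary of $A$. This leaves boundedly many directed paths. Each of them either has no
edge on the boundary of $A$, or lies entirely on it with $A$ on one side. In the second
case its inner vertices lie on no other boundary side.
\end{itemize}

\paragraph{Patches.}
The algorithm assembles abstract copies of tiles. Fix antisymmetric \emph{labels} in
$\{-1,0,1\}^d$ on the edges of $\wt D$ and the half-arcs of $\wt G$, so that the sum
along any closed walk is its homology class.

An \emph{abstract tile} is an oriented triangle or quadrilateral. Each corner has an
\emph{image}, which is a node of $\wt D_{V_0}$ or is blank. The sides have labels in
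$\Z^d$ that sum to zero around the tile. A quadrilateral has four plain sides and a red
or black diagonal. The diagonal is a copy of an arc of $\wt D$: its ends have the
corresponding images, and the label of the arc equals the sum along either pair of sides
joining these ends. A triangle has two plain sides and one tree side. The tree side is
\emph{named} by the left or right side of an edge of $\wt T$ and carries the label of
that edge. Its end at the gate has that gate as image.

A \emph{patch} $P$ is an oriented surface obtained from abstract tiles by gluing pairs of
sides whose labels and images match. Its vertices with non-blank images are its
\emph{nodes}. The nodes and the diagonals form a digraph $H(P)$, which maps to $\wt D$.

Lift our tiling to $\wt\Sigma$, and make every vertex outside $\wt H$ blank. Since the
faces of $H\cup T'$ are discs, the labels extend to the plain sides with entries of
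polynomial size. We get a closed patch $M_0$, and every cluster lifts to a patch inside
it. We restrict all labels and all numbers of tiles to polynomial ranges that
accommodate $M_0$.

The \emph{boundary word} of a patch lists its boundary sides and boundary vertices in
cyclic order along each boundary circle. For a side it records the kind, name and label.
For a vertex it records the image and the numbers of black entering, black leaving and
red arcs, each truncated at two.

A \emph{run} is a sequence of consecutive boundary tree sides, named by one side of a
directed path of $\wt T$, whose inner vertices are as follows. Those at vertices of
$\wt G$ are blank. Those at gates have exactly one arc, which is black and is directed
like the arc of $\wt D$ on that side. A run is determined by its first and last side.
When a boundary is divided into runs and plain sides, the nodes between these are called
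\emph{ports}.

A patch $P$ inside a closed patch $M$ is \emph{$w$-bordered} if
\begin{itemize}
\item its boundary is divided into at most $w$ runs and plain sides, with no name
repeated;
\item inner vertices of runs lie on no other boundary side; and
\item each inner gate of a run has in $M$ exactly one entering and one leaving arc, both
black.
\end{itemize}
We have shown that all lifted clusters are $w$-bordered in $M_0$ for a bounded $w$.
Increase $w$ so that it also bounds the number of intervals of each $I_A$.

A curve in a patch is \emph{free} if its interior avoids vertices and red arcs, and it
crosses black arcs only in their crossing direction. In any patch, a run can be followed
forwards by a free curve. A \emph{track} is a concatenation of free curves joined at
nodes. The nodes on it, including any at its ends, are its \emph{stops}, counted with
multiplicity.

A closed patch $M$, with one designated \emph{root} mapping to each lift of $r$, is
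\emph{valid} if
\begin{enumerate}[(V1)]
\item $M$ is connected and has the Euler characteristic of $\wt\Sigma$;
\item $H(M)$ is strongly connected;
\item some strongly connected red subgraph contains the roots, and the labels of its
directed cycles positively span $\R^d$.
\end{enumerate}
Put $t=2t_0$. A side is \emph{linked} if there are a track from a root to it and a track
from it to a root, each with at most $t$ stops.

The patch $M_0$ is valid by Lemma~\ref{dual}(a). All its tree sides are linked. To reach
one, follow $T'$ from $r$. To return, follow $T'$ down to a good vertex and then take the
chosen path of $f^-$; from a half-arc leaving $X\cup\{r\}$, first go back to its tail.
After a small perturbation, these curves need to stop only at obstacles.

\paragraph{Types.}
A patch is \emph{proper} if each of its components has a boundary, and each node reaches
a boundary vertex and is reached from one. For a bounded $w'$, a \emph{type} specifies
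the number of tiles, the Euler characteristic, a boundary word of at most $w$ runs and
plain sides with no name repeated, at most $w'$ \emph{marks}, and at most $w'$
\emph{facts}. A mark is a specified boundary side, a specified boundary node, or an
unspecified interior node with a specified image. A fact says about two marks $a,b$ that
\begin{itemize}
\item they lie in the same component of the surface; or
\item there is a directed path from $a$ to $b$; or
\item there is a red walk from $a$ to $b$ with a specified label and with no more arcs
than the patch has tiles; or
\item there is a free curve from $a$ to $b$.
\end{itemize}
A patch \emph{has} a type if it is proper, agrees with the specified data, and allows a
placement of the marks that makes all facts true. There are polynomially many types, and
we can test in polynomial time whether a patch has a given one.

\begin{lemma}[Exchange]\label{exchange}
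There is a bounded $w'$ for which the following holds. Let $M$ be valid, and let $P$ be a
$w$-bordered patch formed by some but not all of its tiles. Suppose that all boundary
tree sides of $P$ are linked. Then $P$ has a type such that replacing $P$ by any patch of
that type gives a valid patch $M'$. Moreover, every linked side that is not interior to
$P$ remains linked.
\end{lemma}

\begin{proof}
Every tile contains a node, so (V1) and (V2) imply that $P$ is proper. Let $K_M$ be the
red subgraph from (V3). Labels define a linear map $H_1(M;\R)\to\R^d$ between spaces of
equal dimension. It is onto already on the classes carried by $K_M$. So $K_M$ carries all
homology, and Lemma~\ref{tracks} applies. We choose the marks and facts in four groups,
using the same mark whenever a node recurs.

\emph{Tracks.} Call the boundary sides and the ports \emph{contacts}. If a track stops at
an inner gate of a run, we let it visit a tree side at that gate just before and just
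after the stop. This short passage along the boundary is available in every replacement,
and we regard it as outside $P$. So tracks enter and leave $P$ only at contacts.

For a contact $x$, let $\delta(x)$ be the least number of stops on a track from $x$ to a
root. The function $\delta$ is nondecreasing along each run. Select every port and plain
side with $\delta\le t$. For each run and each $j\le t$, select its last side with
$\delta\le j$, if there is one. For each selected contact, fix a track that attains
$\delta$.

Suppose that such a track visits one run several times between consecutive stops. We
reroute it along the run from the first of these visits to the last. This is possible
even if the last visit is earlier on the run: by Lemma~\ref{tracks}(a), no gate then lies
between the two. Plain sides are treated in the same way. Now each track consists of
boundedly many portions, each of which follows the boundary, lies outside $P$, or is a
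free curve in $P$. Mark the ends of the portions of the third kind, and record them as
facts. The selected tracks then have counterparts in $M'$ with corresponding stops. Do the
same, symmetrically, for tracks from the roots.

Consider a linked side that is not interior to $P$. Follow its track towards a root as far
as the first contact, if there is one. If this contact is on a run, move along the run to
the selected side with the same value of $\delta$. Continue along the selected track. The
number of stops does not increase. Together with the symmetric argument, this shows that
the side is linked in $M'$.

For each run $\sigma$, let $W_\sigma$ be the selected track from a root to its first side,
followed by $\sigma$, followed by the selected track from its last side to a root. This
track has at most $2t$ stops, crosses an arc at each inner gate of $\sigma$, and has a
counterpart in $M'$.

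\emph{Red walks.} Choose at most $2d$ cycles of $K_M$ whose labels positively span $\R^d$.
In $K_M$, take paths from one root to a chosen node of each cycle and to the other root,
if there is one, and paths back. None of these contains an inner gate. Cutting them at
ports and at the chosen nodes leaves boundedly many red walks in $P$. Mark their ends and
any roots in $P$, and record the walks with their labels. The resulting walks in $M'$ form
a subgraph $K_{M'}$ that satisfies (V3).

\emph{Connections.} Let $u$ be a port or a stop of some $W_\sigma$. Choose a directed path
from $u$ to its first node on $K_M$, and continue it inside $K_M$ to a root. For any run
$\sigma'$, the stops of $W_{\sigma'}$ split the first part into at most $2t+1$ subpaths. By
Lemma~\ref{tracks}(b), each subpath contains boundedly many inner gates of $\sigma'$. The
second part contains none. So the path meets the boundary of $P$ a bounded number of
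times. Mark the ends of its portions in $P$, and record these portions as facts. Do the
same with a path from a root to $u$. In $M'$, all ports and all stops of the tracks
$W_\sigma$ are then strongly connected to the roots.

\emph{The surface.} Mark a side on each boundary circle of $P$, and record which of these
lie in the same component. Every component of a replacement has a boundary, so $M'$ is
connected. Its Euler characteristic is unchanged. Thus (V1) holds, and $K_{M'}$ carries all
homology of $M'$.

It remains to check (V2). Suppose that a strong component $Q$ of $H(M')$ has no leaving arc
and misses $K_{M'}$. It contains no port and no stop of any $W_\sigma$. Suppose it contains
an inner gate of a run $\sigma$. This gate has a leaving arc, so it lies on a directed cycle
in $Q$. The cycle uses both arcs at the gate, so it crosses $W_\sigma$. This contradicts
Lemma~\ref{tracks}(c). Hence $Q$ contains no boundary vertex. It cannot lie inside the new
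patch, which is proper. It cannot lie outside, because $H(M)$ was strongly connected. So
every node reaches $K_{M'}$. By symmetry every node is reached from $K_{M'}$, and (V2)
follows.
\end{proof}

\paragraph{The algorithm.}
For a patch $P$, let $\hub(P)$ be the set of vertices of $G$ that have a lift among the
images in $P$. Define $\hub(\partial P)$ in the same way from the boundary vertices. For a
set $I$ of terminals, let $\miss(P,I)$ be the set of vertices $v\in X$ that have an out-arc
whose gate is in $I$ and has no lift among the images in $P$. Put
\[ \cost(P,I)=c\bigl(\hub(P)\setminus\hub(\partial P)\bigr)+c\bigl(\miss(P,I)\bigr). \]

The table has an entry for each type and each union $I$ of at most $w$ intervals of
terminals. We fill it in order of the number of tiles. Every patch with at most two tiles is
a \emph{candidate}, with every $I$. Further candidates come from two stored pairs
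$(P_1,I_1)$ and $(P_2,I_2)$. We glue any two boundary tree sides that are named by the two
sides of one edge, glue an arbitrary matching of boundary plain sides, and take
$I=I_1\cup I_2$. Gluings with mismatched data are discarded. Each entry stores the cheapest
candidate that has its type and its set $I$. For every closed candidate $P$ whose set $I$
contains all terminals, we output $Z=\hub(P)\cup\miss(P,I)$. All this takes polynomial time.

\begin{proof}[Proof of Proposition~\ref{dp}]
For a cluster $A$, let $\bud(A)$ be the cost of the hubs of $H$ in the interior of $A$, plus
the cost of the vertices of $X\setminus T'$ assigned to $A$. A lifted leaf $A$ is a candidate,
and its cost with $I_A$ is at most $\bud(A)$.

Suppose that $A$ has children $A_1,A_2$. Let $B$ be the set of hubs of $H$ that are interior to
$A$ but to neither child. Then $\bud(A)=\bud(A_1)+\bud(A_2)+c(B)$. Suppose that $P_1,P_2$ have
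the boundary words of the lifted children, and glue them in the same way to form $P$. A vertex
of $\hub(\partial P_1)\cup\hub(\partial P_2)$ that is not in $\hub(\partial P)$ belongs to $B$.
Therefore
\[ \cost(P,I_A)\le\cost(P_1,I_{A_1})+\cost(P_2,I_{A_2})+c(B). \]

Starting from $M_0$, process the clusters other than the root from the leaves upwards. When we
reach $A$, its current patch is a candidate of cost at most $\bud(A)$. Earlier replacements
preserved boundary words, so this patch is $w$-bordered. They also kept its boundary tree sides
linked. Replace it by the stored patch for $I_A$ and the type given by Lemma~\ref{exchange}.
This patch is no more expensive, and the closed patch stays valid.

At the root we obtain a valid candidate $P$. Its set $Z$ contains $r$ and satisfies
$c(Z)\le c(O)+\eps\Phi$. The digraph $H(P)$ maps to $\wt D_Z$ and the map preserves labels. So
by (V3), the closed walks of $\wt D_Z$ positively span $H_1(\wt\Sigma;\R)$. Let
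$v\in X\setminus Z$. The gate of every arc leaving $v$ has a lift that is the image of a node of
$H(P)$. This node is not a root, so by (V2) it lies on a closed walk. By Lemma~\ref{dual}(c), no
directed cycle of $G-Z$ passes through $v$.
\end{proof}

\section{The topological results we use}

The first statement combines the grid theorem of Robertson and Seymour \cite{RS} with the fact
that a large grid drawn in a fixed surface has a large subgrid drawn in a disc
\cite{Thomassen,GRS}.

\begin{theorem}\label{grid}
For all $g$ and $k$ there is a $\tau$ with the following property. If a graph of treewidth
greater than $\tau$ is drawn in a surface of Euler genus at most $g$, then there are two
disjoint closed discs, each containing $k$ pairwise disjoint nested cycles of the graph and
bounded by the outermost one.
\end{theorem}

\begin{lemma}\label{start}
Let $O$ be a DFVS, and fix a topological order $F_1,\dots,F_m$ of the faces of $D_O$. Some
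balanced subgraph of a union of at most $2g$ levels has at most $5g$ components and only planar
faces.
\end{lemma}

\begin{proof}
Put $i_0=0$. As long as possible, let $i_k$ be the least index such that the interior of the
closure of $F_{i_{k-1}+1}\cup\dots\cup F_{i_k}$ is not planar. These open sets are disjoint, so
there are at most $g$ of them. Let $K_*$ be the union of the levels just before and just after
the faces $F_{i_k}$. It is balanced, and its faces are planar.

By Lemma~\ref{dual}(a) and Steinitz's theorem, at most $2d\le4g$ directed cycles of $\wt K_*$
positively span the image of $H_1(\wt K_*;\R)$. Keep the components of $K_*$ that contain their
projections. Keep at most $g$ further components, so that the resulting graph $K_0$ carries the
same subspace of $H_1(\Sigma;\Z_2)$ as $K_*$.

The components of $\wt K_0$ are strongly connected, so $\wt K_0$ supports a positive
circulation. Its class can be cancelled by adding multiples of the chosen cycles. Hence $K_0$ is
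balanced. By Poincar\'e--Lefschetz duality, the closed curves in the complement of a graph span
the annihilator of the mod $2$ classes carried by the graph. They therefore span the same space
for $K_0$ as for $K_*$. An open set is planar exactly when the mod $2$ intersection form vanishes
on it, so the faces of $K_0$ are planar.
\end{proof}

\begin{lemma}\label{ring}
Let $J$ be a connected digraph on the sphere, with nonnegative arc lengths and with two distinct
faces beside each arc. Suppose that its faces are ordered $F_1,\dots,F_m$ so that the boundary
$z_i$ of each $E_i=F_1\cup\dots\cup F_i$ is a nonnegative circulation of length at most $L$. Let
$\rho$ be a function on the nodes that varies along any closed walk by at most the length of the
walk. If $\rho(\beta)\le x$ and $\rho(\beta')>x+2L$, then some $z_i$ contains a directed cycle
that separates $\beta$ from $\beta'$ and on which $x<\rho\le x+2L$.
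\end{lemma}

\begin{proof}
Fix faces $a,a'$ incident with $\beta,\beta'$. For a circulation $z$, let $\langle z\rangle$ be
its intersection number with a curve from $a$ to $a'$. We choose the sign so that
$\langle\partial E\rangle=1_E(a')-1_E(a)$ for every union $E$ of faces. Call a connected subgraph
\emph{low} if it has a node with $\rho\le x$. Let $z_i^-$ be the sum of the low components of
$z_i$, and put
\[ p_i=1_{E_i}(a)+\langle z_i^-\rangle . \]
Then $p_0=0$ and $p_m=1$, so $p_i\ne p_{i-1}$ for some $i$.

Let $U$ be the union of the low components of $z_{i-1}+z_i$. Each of them is traced by a closed
walk of length at most $2L$, so $\rho\le x+2L$ on $U$. For $j\in\{i-1,i\}$, define $q_j$ like
$p_j$, but with the part of $z_j$ that lies in $U$ in place of $z_j^-$. The boundary of $F_i$ is
connected and is contained in the support of $z_{i-1}+z_i$. If it lies in $U$, then
$q_i-q_{i-1}=1_{F_i}(a')=0$, because $\beta'\notin U$. Otherwise it misses $U$ and is not low, so
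$q_i-q_{i-1}=1_{F_i}(a)=0$.

Hence $q_j\ne p_j$ for one of the two values of $j$. So some component of $z_j$ lies in $U$, is
not low, and has $\langle\cdot\rangle\ne0$. One of its directed cycles is as required.
\end{proof}

\begin{lemma}\label{tracks}
Let $M$ be a closed connected patch. Let $K$ be a connected red subgraph of $H(M)$ that carries
all of $H_1(M;\R)$. Let $W$ be a track with both ends at nodes of $K$ and with $h$ stops.
\begin{enumerate}[(a)]
\item If $H(M)$ is strongly connected, then no closed free curve crosses an arc.
\item If $H(M)$ is strongly connected, then a directed path whose inner nodes avoid $K$ and the
stops of $W$ is crossed by $W$ at most $h$ times.
\item A directed cycle that avoids $K$ and the stops of $W$ is not crossed by $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
The exact sequence of the pair gives $H_1(M,K;\R)=0$. By duality, every face of $K$ has trivial
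first cohomology and so is a disc.

(a) A closed free curve lies in a face of $K$, so it is null-homologous. Every arc lies on a
directed cycle, and all crossings of the curve with that cycle have the same sign.

(c) The cycle bounds a disc inside a face of $K$, and both ends of $W$ lie outside this disc. All
crossings have the same sign, so there are none.

(b) The graph $H(M)$ is connected and contains $K$, so it is cellular. Draw a digraph with a
vertex at each node and in each face of $H(M)$. Give it an arc across each black arc, in the
crossing direction, and two opposite arcs in each corner. Regard $W$ as a walk in this digraph,
and split the walk into cycles and at most one path. By (a), every cycle that crosses an arc of
$H(M)$ contains a stop. Cut the cycles and the path at the nodes of $K$. At most $h$ of the
resulting pieces cross an arc. Each of them is a simple closed curve in a face of $K$, or a simple
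curve through a face with its ends on $K$, so it separates that face. The interior of the given
path stays in one face of $K$ and crosses each piece in only one direction. So it crosses each
piece at most once.
\end{proof}

\end{document}
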